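\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\gap}{\mathfrak{g}}
\newcommand{\pen}{\mathfrak{p}}
\newcommand{\be}{\mathbf{e}}
\DeclareMathOperator{\las}{las}
\DeclareMathOperator{\gs}{gs}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\inte}{int}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Nonlocal packing densities via lattice models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
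We prove that the packing problem for a convex body cannot always be reduced to a bounded number of bodies. In every sufficiently large dimension we construct a centrally symmetric rational polytope whose translative packing density is given by no local inequality and by no level of the Lasserre hierarchy, and another whose density is transcendental. Both come from a universality theorem: up to a rational affine change, the ground state energy of every finite-range classical lattice model with integer energies is the packing density of such a polytope. By contrast, a sharp local inequality always makes some level of the hierarchy sharp, and this happens for spheres in three dimensions.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Whether a set of bodies forms a packing can be tested two bodies at a time, while its density is a limit over all of space. The known solutions of packing problems bridge this gap with a bounded number of bodies. For centrally symmetric convex bodies in the plane, it is enough to compare each body with its neighbors \cite{FT,Rogers}. The proof of the Kepler conjecture is an inequality for the spheres near a given sphere \cite{Hales,HF}, and the solutions in dimensions $8$ and $24$ use only correlations between pairs \cite{CE,Via,CKMRV}.

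Cohn and Salmon \cite{CS} pointed out that beyond the plane no general reduction of this kind is known, and they doubted that one always exists. They also constructed a Lasserre hierarchy for sphere packing, whose $t$-th level sees $2t$ bodies at once, and proved that it converges to the optimal density. They asked whether it is ever sharp for $t>1$ without being sharp for $t=1$, and raised the possibility that some finite level is sharp in every dimension.

In this paper we prove that for convex bodies there is no reduction to a bounded number of bodies, either by a local inequality or through the hierarchy. To state the result we need some definitions. Let $K=-K$ be a convex body in $\R^n$. A \emph{packing} is a set $X\subseteq\R^n$ in which no two points differ by an element of $\inte 2K$, and it is \emph{saturated} if no point can be added. We refer to the points of $X$ as bodies. Let $\rho(K)$ be the supremum of the number of bodies per unit volume, so that the translative packing density of $K$ is $\vol(K)\rho(K)$. We write $B_R(x)$ for the ball of radius $R$ about $x$.

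The first notion is modeled on Lagarias's account of the Kepler conjecture \cite{Lag}.

\begin{definition}\label{def:local}
A \emph{local inequality} for $K$, with radius $R$ and constant $v>0$, is a bounded Borel function $f(X,x,u)$ of a saturated packing $X$, a body $x\in X$, and a point $u\in\R^n$, such that
\begin{enumerate}
\item $f$ is invariant under simultaneous translation, depends on $X$ only through $X\cap B_R(x)$, and vanishes when $|u-x|>R$,
\item $\sum_{x\in X}f(X,x,u)\le1$ for all $u$, and
\item $\int f(X,x,u)\,du\ge v$ for all $x\in X$.
\end{enumerate}
\end{definition}

Thus space shares out its volume among nearby bodies, with negative shares allowed, and each body collects at least $v$. It follows that $\rho(K)\le1/v$.

The second notion is the hierarchy of \cite{CS}, which builds on work of de Laat and Vallentin \cite{dLV}, with the ball replaced by $K$. It uses correlations at all distances.

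\begin{definition}\label{def:las}
Let $I_t$ be the space of packings with at most $t$ points. A \emph{correlation measure of order $2t$} is a nonnegative, translation-invariant Radon measure $\nu$ on $I_{2t}$ such that $\nu(\{\emptyset\})=1$ and
\[
\int_{I_{2t}}\ \sum_{\substack{S',S''\in I_t\\ S'\cup S''=S}} g(S')g(S'')\,d\nu(S)\ge0
\]
for every compactly supported continuous function $g$ on $I_t$. On one-point sets $\nu$ is a multiple of Lebesgue measure, and $\las_t(K)$ is the supremum of this multiple.
\end{definition}

For the unit ball, $\las_t(K)$ is the quantity $\las'_t(\R^n)$ of \cite{CS}. We always have $\las_t(K)\ge\rho(K)$. A \emph{rational polytope} will mean a convex polytope $K=-K$ with rational vertices.

\begin{theorem}\label{thm:main}
For every sufficiently large $n$ there are a rational polytope $K\subseteq\R^n$ and a constant $c>0$ such that
\begin{enumerate}
\item $\las_t(K)\ge\rho(K)+c/t^2$ for every $t\ge1$, and
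\item every local inequality for $K$ with radius $R\ge1$ has $1/v\ge\rho(K)+c/R^4$.
\end{enumerate}
\end{theorem}

In the plane, a rational polygon has algebraic packing density, because a lattice is optimal. This too fails in high dimensions.

\begin{theorem}\label{thm:trans}
For every sufficiently large $n$ there is a rational polytope in $\R^n$ whose translative packing density is transcendental.
\end{theorem}

Both theorems follow from an exact correspondence with statistical mechanics. A \emph{lattice model} consists of a finite alphabet $\mathcal A$, a box $F\subseteq\Z^d$ containing $0$, and an energy function $\varphi\colon\mathcal A^F\to\{0,1,2,\dots\}$. A \emph{configuration} is a map $\sigma\colon\Z^d\to\mathcal A$. The \emph{ground state energy} $\gs(\varphi)$ is the minimum of $\E\,\varphi(\sigma|_F)$ over stationary random configurations. Equivalently, it is the infimum of the mean energy per site over periodic configurations.

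\begin{theorem}[Universality]\label{thm:univ}
For every lattice model $\varphi$ and every sufficiently large $n$, there are a rational polytope $K\subseteq\R^n$ and a rational number $\kappa>0$ such that
\[
\rho(K)=1-\kappa\gs(\varphi).
\]
\end{theorem}

We do not settle finite convergence for Euclidean balls in high dimensions. Theorem~\ref{thm:main} shows that it cannot follow from convexity and central symmetry alone. In the other direction, Proposition~\ref{prop:finite} shows that a sharp local inequality forces finite convergence. In particular, some finite level is sharp for spheres in $\R^3$, where the first level is not \cite{Li}. The first level is sharp in dimensions $1$, $8$, and $24$, and a proof for dimension $2$ has recently been announced \cite{OpenAI}.

The closest earlier results concern lattice models and nonconvex tiles. Radin \cite{Radin} used tilings to design ground states. Wang and Navascu\'es \cite{WN} showed that the marginals of stationary fields on $\Z^2$ need not form a semialgebraic set, and Watson and Cubitt \cite{WC} and Aharonov and Irani \cite{AI} encoded hard computations in a single ground state energy. Greenfeld and Tao \cite{GT} simulated arbitrary Wang tiles by one nonconvex tile. We borrow the use of sliding columns from cube tilings \cite{LS} and fibered packings \cite{ConS,Salmon}. The principle that a defect must cost more than it can gain is that of Peierls, used for tiling models in \cite{Mie,WC}. Our semidefinite lower bound uses the parity construction of Grigoriev \cite{Gri} and Schoenebeck \cite{Sch}.

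The difficulty in Theorem~\ref{thm:univ} lies in the frustrated case $\gs(\varphi)>0$. There no packing meets all the local demands, and we must find the exact optimum among packings that may stretch, rotate, or contain dislocations. Our polytope is close to the product of a Voronoi cell and a three-dimensional cube, so good packings consist of columns standing over a lattice. Small facets of the Voronoi cell constrain the offsets between neighboring columns, and the offsets in one direction record a configuration. In the other two directions the cross section is a hexagon, within $O(\varepsilon)$ of a square. Ordinarily these hexagons tile. At a site that carries energy they are forced to stand tip to tip, which wastes volume $2\varepsilon$ per body. We show that every other kind of deviation wastes an amount proportional to its size, with a constant independent of $\varepsilon$, while it can save only $O(\varepsilon)$ times as much.

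Throughout, $C$ denotes constants that may change from line to line. Periodic packings come arbitrarily close to $\rho(K)$, and a random translate of a periodic packing is stationary. So for upper bounds it suffices to bound the intensity (the expected number of points per unit volume) of stationary random packings.

\section{A rigid lattice packing}\label{sec:base}

Partition $\{1,\dots,a+1\}$ into two sets $I$ and $J$ of size at least $2$. Let
\[
V=\Big\{x\in\R^{a+1}:\sum_i x_i=0\Big\}\qquad\text{and}\qquad\Lambda=V\cap\Z^{a+1},
\]
and normalize volume so that $\Lambda$ has covolume $1$. The \emph{roots} are the vectors $e_i-e_j$ with $i\ne j$. Let $\Oc$ be the set of vectors
\[
[i,i'|j,j']=e_i+e_{i'}-e_j-e_{j'}\qquad(i\ne i'\in I,\ j\ne j'\in J).
\]

For the standard inner product, the shortest vectors in a nonzero class of $\Lambda/2\Lambda$ are those with entries $0,\pm1$ and a given support. Subtracting a small multiple of $(\sum_{i\in I}x_i)^2$ from the quadratic form makes $\pm w$ the only shortest vectors in the class of each $w\in\Oc$. After a still smaller generic perturbation, every nonzero class has exactly one pair of shortest vectors. We use a rational inner product $\langle\cdot,\cdot\rangle$ of this kind, close to the standard one. The set $\F$ of these shortest vectors contains $\Oc$ and the roots.

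Put $\ell_\mu(u)=\langle u,\mu\rangle/\langle\mu,\mu\rangle$. By Voronoi's criterion \cite{Vor}, the Voronoi cell of $\Lambda$ is
\[
P=\{u\in V:\ell_\mu(u)\le1/2\text{ for all }\mu\in\F\},
\]
with one facet for each $\mu\in\F$. The nonzero lattice points in $2P$ are the elements of $\F$, and $\ell_{\mu'}(\mu)<1$ for distinct $\mu,\mu'\in\F$. For the standard inner product, only the roots give facets. Hence all the other facets of $P$ are small.

\begin{lemma}\label{lem:tiling}
If the translates $x+P$ with $x\in Y$ tile $V$, then $Y$ is a coset of $\Lambda$.
\end{lemma}

\begin{proof}
The facets of $P$ are centrally symmetric, and the projection of $P$ along any ridge is a parallelogram or a centrally symmetric hexagon \cite{McM}. A parallelogram would put two vectors $\mu\pm\mu'$ of the same class in $2P$, so it is always a hexagon.

It suffices to show that the tiling is facet to facet. If not, a ridge of one tile passes through the relative interior of a facet of another. Project the tiles through a generic point of this intersection along the ridge. One of them fills a half-plane, and the other half-plane is tiled by vertex cones of the hexagon. One cone is not enough. Two opposite cones do not fit in a half-plane, and any other two distinct cones have angle sum greater than $\pi$. This is a contradiction.
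\end{proof}

Suppose we are given vectors $g_1,\dots,g_{d+1}\in\Oc$ and disjoint subsets $W$, $T_1,\dots,T_{d+1}$ of $\Oc$. Assume that each $T_k$ spans $V$ and satisfies a relation $\sum_{w\in T_k}c_ww=0$ in which no coefficient vanishes. For a small rational $\eta>0$ and $w\in T_k$, let
\[
\tilde\ell_w(u)=\frac{\ell_w(u)+\eta\sgn(c_w)\langle u,g_k\rangle}{1+\eta\sgn(c_w)\langle w,g_k\rangle}.
\]
Starting from the inequalities $|\ell_\mu(u)|<1$ that define $\inte2P$, define an open polytope $\Omega$ by making two replacements:
\[
|\ell_w(u)|<1-3\eta\quad\text{for }w\in W,\qquad|\tilde\ell_w(u)|<1\quad\text{for }w\in T_1\cup\dots\cup T_{d+1}.
\]
The first makes room for constraints between columns. The second penalizes small rotations, which would otherwise cost nothing to first order.

Let $p(z)=\max(0,1-\|z\|_\Omega)$, where $\|\cdot\|_\Omega$ is the norm with open unit ball $\Omega$. A set $Y\subseteq V$ is \emph{admissible} if $p(x-x')\le1/2$ for all distinct $x,x'\in Y$. Its \emph{tiles} are the sets $x+P$. The \emph{slack} $s_R(Y,u)$ is the volume of the part of $B_R(u)$ not covered by tiles, plus the sum of $p(x-x')$ over pairs of points of $Y$ in $B_R(u)$. If $Y$ is random and stationary, let $\gap$ be the probability that $0$ is not covered, and let $\pen$ be the expected sum of $p(x-x')$ over pairs, per unit volume. Then $\E\,s_R(Y,0)\le C(\gap+\pen)$, where $C$ depends only on $a$ and $R$.

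\begin{proposition}\label{prop:base}
The inner product can be chosen so that, for every sufficiently small $\eta$, there are $R$ and $C$ for which every admissible $Y$ has the following properties.
\begin{enumerate}
\item If $x,x'\in Y$ and $\mu\in\F$ satisfy $|x'-x-\mu|\le1/10$, then
\[
|\ell_\mu(x'-x)-1|\le Cs_R(Y,x).
\]
\item If $s_R(Y,u)=0$ for all $u$, then $Y$ is a coset of $\Lambda$.
\item If $Y$ is stationary, its intensity is at most $1-\gap/2+C\pen$.
\item If $Y$ is stationary, then with probability at least $1-C(\gap+\pen)$ the points $0$ and $g_k$ each lie in exactly one tile, and the centers $x$ and $x'$ of these tiles satisfy $|x'-x-g_k|\le1/10$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $R_0\ge10$ with $P\subseteq B_{R_0/10}(0)$, and take $R_1$ much larger, both depending only on $a$. Call $Y$ \emph{regular at $u$} if there is a coset $x_0+\Lambda$ such that, inside $B_{R_1}(u)$, each point of either set is within $\delta$ of the other set. We will choose the inner product, then $\delta\le1/20$, and then $\eta$. The symbol $C_0$ denotes constants that depend only on $a$.

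Given the inner product and $\delta$, there are $R\ge R_1$ and $c>0$ such that
\begin{equation}\label{eq:reg}
\eta<c\text{ and }s_R(Y,u)<c\quad\Longrightarrow\quad Y\text{ is regular at }u.
\end{equation}
Indeed, a sequence of counterexamples with $R\to\infty$ and $c\to0$ would have a subsequence converging to a tiling by $P$, contrary to Lemma~\ref{lem:tiling}.

Suppose $Y$ is regular at $u$. Put $s=s_{R_1}(Y,u)$, and write the nearby points of $Y$ as $x_0+\lambda+f(\lambda)$ with $|f(\lambda)|\le\delta$. For a root $r$, call $\langle f(\lambda+r)-f(\lambda),r\rangle$ a \emph{strain}. A root facet contains a central disk of fixed radius whose distance from all tiles other than its own two is bounded below. A positive strain therefore opens an uncovered cylinder, whose volume is at least a fixed multiple of the strain. A negative strain equals $-\langle r,r\rangle p(z)$, where $z$ is the difference of the two points. So all strains in $B_{R_1/2}(u)$ have absolute value at most $C_0s$.

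Let $D_i$ be the difference operator along the basis vector $r_i=e_i-e_{a+1}$, and let $M_{ij}=\langle D_if,r_j\rangle$. The strains along $r_i$ and $r_i-r_j$ are $M_{ii}$ and $M_{ii}+M_{jj}-M_{ij}-M_{ji}$. Hence $D_kM_{ij}$ is antisymmetric in $i,j$ up to $C_0s$, and it is symmetric in $k,i$. Three applications of each symmetry show that $|D_kM_{ij}|\le C_0s$. Thus there is a skew-adjoint map $A$ such that
\begin{equation}\label{eq:rigid}
|f(\lambda')-f(\lambda)-A(\lambda'-\lambda)|\le C_0s\qquad\text{throughout }B_{R_0}(u).
\end{equation}
Since $\langle A\mu,\mu\rangle=0$, the points $x$ and $x'$ indexed by $\lambda$ and $\lambda+\mu$ satisfy
\begin{equation}\label{eq:strain}
|\ell_\mu(x'-x)-1|\le C_0s.
\end{equation}
This proves (1) when $Y$ is regular at $x$, and otherwise (1) is trivial by \eqref{eq:reg}. For small $\delta$, two nearby tiles can overlap only if their indices differ by some $\mu\in\F$ and $\ell_\mu(x'-x)<1$. So if the slack vanishes everywhere, the tiles form a tiling, and (2) follows from Lemma~\ref{lem:tiling}.

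For (3), let $\mathfrak o$ be the expectation of $\max(0,m-1)$, where $m$ is the number of tiles containing $0$. The intensity is $1-\gap+\mathfrak o$. We bound $\mathfrak o$ by the volumes of the intersections of pairs of tiles that meet $B_1(0)$.

Suppose first that $Y$ is regular at $0$. An intersection lies in the cap of depth $1-\ell_\mu(x'-x)$ next to the facet $\mu$. If $\mu$ is a root, this depth is $p(x'-x)$. If not, the depth is at most $C_0s$ and also at most $C_0\delta$. The cross sections of the cap then have area at most $\theta$, where $\theta\to0$ as the inner product tends to the standard one and $\delta\to0$. So the regular case contributes at most $C_0\theta(\gap+\pen)+C\pen$ to $\mathfrak o$. We choose the inner product and $\delta$ so that $C_0\theta\le1/4$.

In any case, an intersection has volume at most $C(\eta+p(x'-x))$. By \eqref{eq:reg}, the irregular case has probability at most $C(\gap+\pen)$, and these two constants do not depend on $\eta$. For small $\eta$ it thus contributes at most $\gap/4+C\pen$. Hence $\mathfrak o\le\gap/2+C\pen$, which proves (3).

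For (4), return to \eqref{eq:rigid}, and let constants depend on $\eta$. For $w\in T_k$, two points whose indices differ by $w$ have difference $z=w+Aw+O(s)$, and $\tilde\ell_w(z)=\|z\|_\Omega\ge1-s$. It follows that $\sgn(c_w)\langle Aw,g_k\rangle\ge-Cs$. These quantities, weighted by $|c_w|$, sum to zero, so each of them is $O(s)$. Because $\langle Aw,g_k\rangle=-\langle w,Ag_k\rangle$ and $T_k$ spans $V$, we obtain $|Ag_k|\le Cs$, and so $f(\lambda+g_k)-f(\lambda)=O(s)$.

Consequently, for each $x\in Y$, all points $u\in x+P$ outside a set of volume $Cs_R(Y,x)$ have $u+g_k\in x'+P$ for some $x'\in Y$ with $|x'-x-g_k|\le1/10$. This is trivial if $Y$ is not regular at $x$. The exceptional sets cover a fraction at most $C(\gap+\pen)$ of space. A point fails to be covered exactly once with probability at most $\gap+\mathfrak o$, and (4) follows.
\end{proof}

\section{Lattice models as difference constraints}\label{sec:diff}

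The polytope will see only the offsets between columns, so we first express the model $\varphi$ in terms of differences. Let $\Gamma=\Z^{d+1}$, with standard basis $\be_1,\dots,\be_{d+1}$. Write $\be_*=\be_{d+1}$, and write $z'\in\Z^d$ for the first $d$ coordinates of $z\in\Gamma$. Let $\Gamma_1=\{-2,\dots,2\}^{d+1}$, and fix an integer $m\ge3$ with $m>2\max\varphi$.

A \emph{label} $\tau$ consists of a residue in $(\Z/m\Z)^{d+1}$ and a pattern in $\mathcal A^F$, whose energy we denote by $\varphi(\tau)$. The label is \emph{marked} if the last coordinate of its residue is one of $0,2,\dots,2\varphi(\tau)-2$. For nonzero $\gamma\in\Gamma_1$, a pair $(\tau_1,\tau_2)$ is \emph{$\gamma$-compatible} if the second residue is the first plus $\gamma$, and the patterns, placed on $F$ and $\gamma'+F$, agree where they overlap. Compatible labels are distinct. A labeling of $\Gamma$ is \emph{valid} if the labels at $z$ and $z+\gamma$ are always $\gamma$-compatible. Each configuration $\sigma$ gives a valid labeling, with residue $z$ and pattern $\sigma|_{z'+F}$ at $z$. Up to translation, all valid labelings arise in this way.

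Number the labels $1,\dots,l$, put $\omega=10^{-l-2}$, and give label $\tau$ the value $v_\tau=10^\tau\omega$. Let $S_\gamma$ be the set of numbers $v_{\tau_2}-v_{\tau_1}$ for $\gamma$-compatible pairs. Let $S_*\subseteq S_{\be_*}$ consist of those for which $\tau_1$ is marked. These numbers are multiples of $10\omega$ in $[-1/100,1/100]$, and each determines its pair.

\begin{definition}
A \emph{solution} is a function $h\colon\Gamma\to\R/\Z$ such that $h(z+\gamma)-h(z)\in S_\gamma$ for all $z$ and all nonzero $\gamma\in\Gamma_1$. The edge from $z$ to $z+\be_*$ is \emph{active} if $h(z+\be_*)-h(z)\in S_*$. A site is \emph{locked} if it lies on an active edge.
\end{definition}

The values of the labeling attached to $\sigma$ form a solution $h_\sigma$. Among any $m$ consecutive sites above $z'$, exactly $2\varphi(\sigma|_{z'+F})$ are locked.

\begin{lemma}\label{lem:decode}
Every solution has the form $h(z)=c\pm v_{\tau(z)}$, where $z\mapsto\tau(\pm z)$ is a valid labeling and the two signs agree. The sign and the label $\tau(z)$ are determined by the differences of $h$ on $z+\{0,1,2\}^{d+1}$.
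\end{lemma}

\begin{proof}
Replace each difference $v_{\tau_2}-v_{\tau_1}$ by the vector $e_{\tau_2}-e_{\tau_1}\in\Z^l$. If three differences sum to zero modulo $1$, then so do the corresponding vectors, as one sees digit by digit. So a window $z+\{0,1,2\}^{d+1}$ maps to a set in $\Z^l$ in which any two points differ by such a vector. Translate one point to the origin. Any two of the others then share their positive term or their negative term, and it follows that all of them share the same term. Thus the set lies in a translate of $\{e_\tau\}$ or of $\{-e_\tau\}$. Any three of its points determine the sign and the translate. Adjacent windows share more than three points, so these descriptions agree.
\end{proof}

We need an energy bound that tolerates errors. Fix a radius $R_2$ that is large compared with $m$ and $F$. Let $b(z,\gamma)\in S_\gamma\cup\{\text{undefined}\}$ be a stationary random field on $\Gamma$. Call a site \emph{sound} if, within distance $R_2$ of it, $b$ agrees with the differences of some solution. A sound site then has a well-defined sign and label, and it is either locked or not.

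\begin{lemma}\label{lem:robust}
If $0$ is unsound with probability $q$, then
\[
\Pr(0\text{ is sound and locked})\ge\frac{2\gs(\varphi)}m-Cq.
\]
\end{lemma}

\begin{proof}
Let $\sigma^*$ be a stationary configuration of minimal energy, independent of $b$. Define a stationary configuration $\sigma^+$ as follows. If $(z',0)$ is sound with sign $+$, let $\sigma^+(z')$ be the letter at the origin of its pattern. Otherwise let $\sigma^+(z')=\sigma^*(z')$.

If all sites of $F\times\{0\}$ are sound, they have the same sign. In that case $\sigma^+|_F$ is the pattern of $\tau(0)$ if the sign is $+$, and it is $\sigma^*|_F$ if the sign is $-$. Therefore
\[
\gs(\varphi)\le\E\,\varphi(\sigma^+|_F)\le\E[\varphi(\tau(0));+]+\gs(\varphi)\Pr(-)+Cq.
\]
This gives $\E[\varphi(\tau(0));+]\ge\gs(\varphi)\Pr(+)-Cq$. Reflecting $\Gamma$ gives the same inequality for the other sign, and so $\E[\varphi(\tau(0));\text{sound}]\ge\gs(\varphi)-Cq$. Finally, if the sites $0,\be_*,\dots,(m-1)\be_*$ are all sound, then exactly $2\varphi(\tau(0))$ of them are locked. The lemma follows by stationarity.
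\end{proof}

\section{The polytope and its packings}\label{sec:poly}

\subsection{Choosing the facets}

Let $a=n-3$ be large. Give each index $i$ a \emph{type} $(\gamma_i,\chi_i,\psi_i)$ in $\Gamma_1\times\{0,\frac12\}^2$, distributing the indices as evenly as possible among the types and between $I$ and $J$. Extending additively gives a homomorphism
\[
(\pi,\chi,\psi)\colon\Lambda\to\Gamma\times(\tfrac12\Z/\Z)^2,
\]
whose value is the type of a lattice vector. When $\chi$ and $\psi$ appear as real numbers, we take them in $\{0,\frac12\}$. Every type of an index is also the type of a vector in $\Oc$. Choose $g_k\in\Oc$ of type $(\be_k,0,0)$, and put $g(z)=\sum_kz_kg_k$ for $z\in\Gamma$.

Let $N$ be the group generated by the vectors $w\in\Oc$ with $\pi(w)=0$. We need two facts about it:
\begin{gather}
e_i-e_{i'}\in N\quad\text{if $\gamma_i=\gamma_{i'}$ and $i,i'$ are both in $I$ or both in $J$},\label{eq:N1}\\
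w-g(\pi(w))\in N\quad\text{for every }w\in\Oc.\label{eq:N2}
\end{gather}
The first holds because $e_i-e_{i'}$ is a difference of two generators. So modulo $N$ we can write $e_i$ as $a_{\gamma_i}$ for $i\in I$ and as $b_{\gamma_i}$ for $i\in J$. The generators give $a_{\gamma_1}+a_{\gamma_2}=b_{\gamma_3}+b_{\gamma_4}$ whenever $\gamma_1+\gamma_2=\gamma_3+\gamma_4$. It follows that $2a_0=2b_0$, and that $a_\gamma-a_0=b_\gamma-b_0$ is an additive function of $\gamma$. This proves \eqref{eq:N2}.

\begin{lemma}\label{lem:color}
Fix $k$. For large $a$, the set $\Oc$ can be colored with $k$ colors so that, for each color, every $w\in\Oc$ equals $w_1+w_2-w_3$ for vectors $w_1,w_2,w_3\ne w$ that have this color and the same type as $w$.
\end{lemma}

\begin{proof}
If $i''\in I$ and $j''\in J$ are new indices with the same types as $i$ and $j$, then
\[
[i,i'|j,j']=[i'',i'|j,j']+[i,i'|j'',j']-[i'',i'|j'',j'].
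\]
This gives at least $a/C$ disjoint triples for each $w$. In a random coloring, none of them has a prescribed color with probability at most $(1-k^{-3})^{a/C}$. There are at most $k(a+1)^4$ events to avoid.
\end{proof}

Each color class therefore spans $V$ and contains vectors of every type in $\Gamma_1\times\{0,\frac12\}^2$. Its vectors with $\pi=0$ generate $N$. Each of its vectors is a combination of the others, so a generic linear relation among them has no zero coefficient. We use $d+1$ color classes as $T_1,\dots,T_{d+1}$.

From the other classes we choose the set $W$, and we attach to each $w\in W$ an open box $Q_w\subseteq(-1,1)^3$ of forbidden offsets. Sides that are not mentioned are $(-1,1)$.
\begin{enumerate}
\item (Ties) For $j=1$ and for $j=3$, take all vectors $w$ of one color with $\pi(w)=0$. The $j$-th side of $Q_w$ is $(\chi(w)-1,\chi(w))$.
\item (Spacer) Take one vector of type $(0,0,\frac12)$. Its second side is $(-\frac12,\frac12)$.
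\item (Data) For each nonzero $\gamma\in\Gamma_1$ and each arc of $(\R/\Z)\setminus S_\gamma$, take one vector of type $(\gamma,0,0)$. Its first side is an interval representing the arc.
\item (Locks) For each $s\in S_*$ and $\chi\in\{0,\frac12\}$, take one vector of type $(\be_*,\chi,\frac12)$. Its first side is $(s+\chi-\omega,s+\chi+\omega)$, and its second side is $(-\frac12,\frac12)$.
\end{enumerate}
Each of these choices uses a new color, and the number of colors depends only on the model. Now choose the inner product and $\eta$ by Proposition~\ref{prop:base}.

\subsection{The polytope}

For a small rational $\varepsilon\ge0$, let
\[
H=\{y\in\R^3:|y_1|\le\tfrac12,\ |y_2|\le\tfrac12,\ |y_3|\le\tfrac12+\varepsilon(1-4|y_2|)\}.
\]
This hexagonal prism has volume $1$, and we think of $y_3$ as vertical. It tiles under the lattice generated by $(1,0,0)$, $(0,1,0)$, and $(0,\frac12,1)$. It also packs, tip to tip, under $\Z^2\times(1+2\varepsilon)\Z$.

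Let $D$ be the set of $(u,y)\in V\times\inte2H$ that satisfy the following conditions. The point $u$ obeys all the inequalities defining $\Omega$ except those for $W$. For each $w\in W$, with $Q_w=\prod_j(\alpha_j,\beta_j)$, both $(u,y)$ and $(-u,-y)$ satisfy
\[
\ell_w(u)<1+\eta(y_j-\alpha_j)\quad\text{and}\quad\ell_w(u)<1+\eta(\beta_j-y_j)\qquad(j=1,2,3).
\]
Our polytope is $K=\overline D/2$ for a small $\varepsilon>0$. It is rational in the coordinates given by a basis of $\Lambda$, and a packing is a set in which no two points differ by an element of $D$.

If $\eta$ is small, independently of $\varepsilon$, then $D$ has three properties.
\begin{enumerate}
\item[(D1)] It contains $\Omega\times\inte2H$.
\item[(D2)] For $\lambda\in\Lambda$ and $y\in\inte2H$, we have $(\lambda,y)\in D$ if and only if $\lambda=0$, or $\pm(\lambda,y)\in\{w\}\times Q_w$ for some $w\in W$.
\item[(D3)] If $u$ is close enough to $w\in W$, $y\in\inte2H$, and $(u,y)\notin D$, then some $y_j$ is within $|\ell_w(u)-1|/\eta$ of the complement of the $j$-th side of $Q_w$.
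\end{enumerate}
The first is immediate. The other two hold because $\pm\F$ are the only nonzero lattice points near $2P$, and near $w$ only the inequalities involving $\ell_w$ or $\tilde\ell_w$ can fail.

\subsection{Packings from configurations}

Given a configuration $\sigma$, let $X(\sigma)=\bigcup_{\lambda\in\Lambda}\{\lambda\}\times X_\lambda$, with the \emph{columns} $X_\lambda$ defined as follows. The first coordinate ranges over $h_\sigma(\pi(\lambda))+\chi(\lambda)+\Z$. The pair $(y_2,y_3)$ ranges over
\[
\begin{cases}
(\psi(\lambda),\chi(\lambda))+\Z(1,0)+\Z(\frac12,1)&\text{if $\pi(\lambda)$ is not locked, and}\\
(\psi(\lambda)+\Z)\times(1+2\varepsilon)(\chi(\lambda)+\Z)&\text{if $\pi(\lambda)$ is locked.}
\end{cases}
\]

\begin{proposition}\label{prop:lower}
For every $\sigma$, the set $X(\sigma)$ is a saturated packing. The mean density of the columns above any $m$ consecutive sites over $z'$ is $1-\kappa\varphi(\sigma|_{z'+F})$, where
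\[
\kappa=\frac{4\varepsilon}{m(1+2\varepsilon)}.
\]
In particular, $\rho(K)\ge1-\kappa\gs(\varphi)$.
\end{proposition}

\begin{proof}
We apply (D2). Each column is a packing by $H$. Columns joined by a tie or by the spacer are both locked or both unlocked. Across a tie, the first coordinates differ by $\chi(w)+\Z$, and the third by $\chi(w)+\Z$ or $(1+2\varepsilon)(\chi(w)+\Z)$. Across the spacer, a difference with $|y_3|<1$ has $y_2\in\frac12+\Z$. The data boxes are avoided because $h_\sigma$ is a solution. A difference can lie in the first side of a lock box only if the corresponding edge is active. Then both columns are locked, so $y_2\in\frac12+\Z$.

Thus $X(\sigma)$ is a packing. It is saturated by (D1), since $\Lambda+\Omega=V$ and $X_\lambda+\inte2H=\R^3$. Unlocked columns have density $1$ and locked columns have density $1/(1+2\varepsilon)$, which gives the formula. For the last assertion, let $\sigma$ range over periodic configurations.
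\end{proof}

\section{The upper bound}\label{sec:upper}

To finish the proof of Theorem~\ref{thm:univ}, we show that for small $\varepsilon$ no packing does better. We write a body as $\xi=(u_\xi,y_\xi)$, and we denote the coordinates of $y_\xi$ by $y_j(\xi)$.

\subsection{Ideal packings}

When $\varepsilon=0$, the prism $H$ is a unit cube, and we call $y_\xi+H$ the cube of $\xi$. An \emph{ideal packing} is a packing for $\varepsilon=0$ in which the sets $(u_\xi+P)\times(y_\xi+H)$ cover space.

\begin{lemma}\label{lem:ideal}
After a translation, every ideal packing lies in $\Lambda\times\R^3$, and the cubes in each column tile $\R^3$. There are functions $h_1,h_3\colon\Lambda\to\R/\Z$ such that
\begin{enumerate}
\item $y_j\equiv h_j(\lambda)$ throughout column $\lambda$, for $j=1,3$,
\item $h_j(\lambda+\lambda')=h_j(\lambda)+\chi(\lambda')$ for $\lambda'\in N$ and $j=1,3$, and
\item for each $\lambda$, the function $z\mapsto h_1(\lambda+g(z))$ is a solution.
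\end{enumerate}
\end{lemma}

\begin{proof}
Call $y\in\R^3$ generic if it lies in none of the planes spanned by facets of the cubes. For generic $y$, the points $u_\xi$ for which the cube of $\xi$ contains $y$ form a coset of $\Lambda$, by (D1) and Proposition~\ref{prop:base}(2).

For each $j$ there is a tie or spacer $w_j\in N$ whose box has $j$-th side $(-\frac12,\frac12)$. Move $y$ parallel to the $j$-th axis, and suppose it leaves the cube of a body $\xi$. Just before that moment, it also lies in the cube of a body $\zeta$ with $u_\zeta=u_\xi+w_j$. The two cubes overlap, so by (D2) their $j$-th coordinates differ by at least $\frac12$. Hence $y$ does not leave the cube of $\zeta$ at that moment, and the coset does not change. Any two generic points are joined by three such moves, which proves the first assertion.

For $j=1,3$, let $h_j(\lambda,y)$ be the $j$-th coordinate, modulo $1$, of the body in column $\lambda$ whose cube contains $y$. It is constant as $y$ moves parallel to the $j$-th axis, because the cubes cut that line into unit intervals. Applying (D2) to the bodies along this line shows that $h_j(\lambda+w,y)-h_j(\lambda,y)=\chi(w)$ for each tie $w$ attached to coordinate $j$. These ties generate $N$, so (2) holds for each $y$.

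If $y$ moves parallel to another axis $i$, then $h_j(\lambda,y)$ can change only when $y$ leaves a cube of column $\lambda$. At that moment $h_j(\lambda+w_i,y)$ does not change, so neither does $h_j(\lambda,y)$. This proves (1) and (2). Finally, (3) follows from the data boxes, (2), and \eqref{eq:N2}.
\end{proof}

By (1), each column is a union of \emph{rows} parallel to the second axis, and in each row $y_2$ runs over a coset of $\Z$. Call column $\lambda$ \emph{locked} if $0$ is locked in the solution (3).

Suppose $\lambda$ is locked. By (2) and \eqref{eq:N2}, there are $s\in S_*$ and a sign such that both locks $w$ attached to $s$ satisfy $h_1(\lambda\pm w)-h_1(\lambda)=\pm(s+\chi(w))$. The two values of $h_3(\lambda\pm w)$ differ by $\frac12$. So for one of these locks, $h_3(\lambda\pm w)-h_3(\lambda)$ has a representative in $[\frac14,\frac34]$.

Now take two rows of column $\lambda$, one directly above the other. Column $\lambda\pm w$ has a row at first offset $\pm(s+\chi(w))$ whose height is between theirs, at least $\frac14$ from each. We call it their \emph{guide row}. By (D2), its second coordinates differ from those in both rows by $\frac12+\Z$. In particular, a locked column is invariant under translation by $(0,0,1)$.

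\subsection{Gaps in locked columns}

Fix a radius $R_3$ that is large compared with the radii and lattice vectors used so far. Then fix a small $\delta_1>0$. We will take $\varepsilon$ small after that, and from now on no constant depends on $\varepsilon$.

Let $X$ be a stationary random packing with intensity $\rho$. A point of $V\times\R^3$ is \emph{good} if there is an ideal packing such that, within distance $R_3$ of the point, each body of either packing is within $\delta_1$ of a body of the other. A good body is \emph{locked} if its ideal counterpart is in a locked column. This does not depend on the choice of ideal packing, because it is determined by two offsets in the finite set $S_{\be_*}$.

A locked body $\xi$ has a \emph{successor} $\xi'$, which is the body near $\xi+(0,(0,0,1))$. Put
\[
\Delta(\xi)=|u_{\xi'}-u_\xi|+|y_1(\xi')-y_1(\xi)|+|y_2(\xi')-y_2(\xi)|.
\]
Let $G_\xi\subseteq\R^3$ be the open set of points that lie directly above $y_\xi+H$ and directly below both $y_{\xi'}+H$ and $y_\xi+(0,0,1+2\varepsilon)+H$. For bodies that are not locked, let $G_\xi=\emptyset$ and $\Delta(\xi)=0$.

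The region between $H$ and $H+(0,0,1+2\varepsilon)$ has height $8\varepsilon|y_2|$ and volume $2\varepsilon$. By (D1) we have $y_{\xi'}-y_\xi\notin\inte2H$, so $y_3(\xi')-y_3(\xi)\ge1+2\varepsilon-4\varepsilon\Delta(\xi)$. The lower surface of $H$ has slope $4\varepsilon$. Therefore every locked body satisfies
\begin{equation}\label{eq:volG}
2\varepsilon-16\varepsilon\Delta(\xi)\le\vol(G_\xi)\le2\varepsilon.
\end{equation}

The \emph{cell} of $\xi$ is $(u_\xi+P)\times((y_\xi+\inte H)\cup G_\xi)$. Let $\gap$ be the probability that the origin lies in no cell. Let $U(\xi)$ be the volume of the part of $B_{R_3}(\xi)$ that lies in no cell. For $y\in\R^3$, define the \emph{slice}
\[
Y(y)=\{u_\xi:y\in(y_\xi+\inte H)\cup G_\xi\}.
\]

We claim that two bodies $\xi$ and $\zeta$ contributing to $Y(y)$ have $p(u_\xi-u_\zeta)=0$, unless $y$ lies in exactly one of $G_\xi$ and $G_\zeta$, and that
\begin{equation}\label{eq:pen}
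p(u_\xi-u_\zeta)\le C\Delta(\xi)\qquad\text{if }y\in G_\xi\setminus G_\zeta.
\end{equation}
If $y$ lies in neither set, the claim is (D1). If it lies in both, apply (D1) at the point $y-(0,0,\frac12)$. In the remaining case, the vertical line through $y$ meets $y_\zeta+H$ in an interval of length at least $1-2\varepsilon$. This is longer than the space between $y_\xi+H$ and $y_{\xi'}+H$, so the prism of $\zeta$ overlaps one of these two. Hence $u_\zeta-u_\xi$ or $u_\zeta-u_{\xi'}$ lies outside $\Omega$, which gives \eqref{eq:pen}. In particular, every slice is admissible.

\begin{lemma}\label{lem:good}
If $\varepsilon$ is small, then with probability at least $1-C\gap$ every point of $B_{R_3}(0)$ is good.
\end{lemma}

\begin{proof}
Consider a sequence of packings with $\varepsilon\to0$ in which the volume outside the cells tends to zero in every ball. A subsequence converges, and its limit is ideal because the sets $G_\xi$ have volume $O(\varepsilon)$. So there are $R_4$ and $c>0$ such that, for small $\varepsilon$, the conclusion holds whenever the cells miss a volume less than $c$ in $B_{R_4}(0)$. Now apply Markov's inequality.
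\end{proof}

The next lemma is the heart of the proof. It says that a locked column cannot shift sideways without creating a proportional amount of empty space outside the sets $G_\xi$.

\begin{lemma}\label{lem:jump}
Every locked body satisfies $\Delta(\xi)\le CU(\xi)$.
\end{lemma}

\begin{proof}
Write $U=U(\xi)$. We may assume that $U$ is smaller than any fixed constant. Fix an ideal packing near $\xi$. When we speak of the column or cube of a nearby body, we mean that of its ideal counterpart. Let $\lambda$ be the column of $\xi$ and $\xi'$.

Suppose that $\zeta$ is in column $\lambda+\mu$ with $\mu\in\F$, and that its cube overlaps the cubes of both $\xi$ and $\xi'$ in boxes with sides at least $\frac14$. We claim that
\begin{equation}\label{eq:star}
|\ell_\mu(u_\zeta-u_\xi)-1|\le CU\qquad\text{and}\qquad|\ell_\mu(u_\zeta-u_{\xi'})-1|\le CU.
\end{equation}
Remove from the first overlap all points within $10(\delta_1+\varepsilon)$ of the boundary of a cube in a nearby column. What remains has volume at least $1/100$. For $y$ in this set, $Y(y)$ contains $u_\xi$ and $u_\zeta$, and no set $G$ contributes to it near $u_\xi$. So $s_R(Y(y),u_\xi)$ is just an uncovered volume, and its integral over these $y$ is at most $U$. Choose $y$ for which it is at most $100U$, and apply Proposition~\ref{prop:base}(1). The same argument applies to $\xi'$.

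We first bound $u_{\xi'}-u_\xi$. Call a root $r$ useful if $h_3(\lambda+r)-h_3(\lambda)$ is at distance at least $\frac14$ from $\Z$. In that case, take $\zeta$ in column $\lambda+r$ whose cube contains the center of the facet shared by the cubes of $\xi$ and $\xi'$. Then \eqref{eq:star} gives $|\ell_r(u_{\xi'}-u_\xi)|\le CU$.

Choose $i,i'\in I$ with $\gamma_i=\gamma_{i'}$ and $\chi_i\ne\chi_{i'}$. By \eqref{eq:N1} and Lemma~\ref{lem:ideal}(2), the root $e_i-e_{i'}$ is useful, and for every other index $k$ at least one of $e_i-e_k$ and $e_{i'}-e_k$ is useful. So the useful roots span $V$, and $|u_{\xi'}-u_\xi|\le CU$.

Next we bound $y_j(\xi')-y_j(\xi)$ for $j=1,2$. In each case we find two bodies $\zeta_-$ and $\zeta_+$ in one column, whose ideal offsets from $\xi$ in direction $j$ are $-\frac12$ and $\frac12$, and which hold $\xi$ and $\xi'$ between them.
\begin{itemize}
\item For $j=2$, take the two bodies of the guide row with these offsets.
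\item For $j=1$, take a tie $w$ attached to the first coordinate with $\chi(w)=\frac12$. Column $\lambda+w$ has two rows with first offsets $\pm\frac12$ and third offset $\frac12$. Their facets cut the $y_2$-range of the cube of $\xi$ into at most three intervals. Take the two bodies whose cubes extend over the longest interval.
\end{itemize}

In both cases \eqref{eq:star} applies to $\zeta_\pm$, and the cubes of $\zeta_-$ and $\zeta_+$ share a rectangle with sides at least $\frac13$. If $y_j(\zeta_+)-y_j(\zeta_-)$ exceeds $1$, a slab opens between the two prisms. The part of this slab over the middle of the rectangle, multiplied by a ball about $u_{\zeta_+}$ of fixed radius, meets no cell. Hence
\[
y_j(\zeta_+)-y_j(\zeta_-)\le1+CU.
\]
The other two coordinates of the offsets between $\zeta_\pm$ and $\xi$ lie inside the corresponding sides of the box, with a fixed margin. So (D3) and \eqref{eq:star} give
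\[
y_j(\zeta_-)+\tfrac12-CU\le y_j(\xi)\le y_j(\zeta_+)-\tfrac12+CU.
\]
The same inequalities hold for $\xi'$. Both coordinates therefore lie in an interval of length $CU$.
\end{proof}

\subsection{Counting locked bodies}

Let $\rho_*$ be the intensity of the locked bodies. The expected sum of $U(\xi)$ per unit volume is at most $C\gap$, and by Lemma~\ref{lem:jump} so is that of $\Delta(\xi)$. We apply Proposition~\ref{prop:base} to the stationary set $Y(0)$. Its uncovered fraction is $\gap$. By \eqref{eq:volG} and \eqref{eq:pen} it has
\begin{equation}\label{eq:pg}
\pen\le C\varepsilon\gap,
\end{equation}
and by \eqref{eq:volG} its intensity is at least $\rho+2\varepsilon\rho_*-C\varepsilon\gap$. Part (3) of the proposition now gives
\begin{equation}\label{eq:volume}
\rho+2\varepsilon\rho_*\le1-\gap/2+C\varepsilon\gap.
\end{equation}

\begin{lemma}\label{lem:count}
We have $(1+2\varepsilon)\rho_*\ge2\gs(\varphi)/m-C\gap$.
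\end{lemma}

\begin{proof}
For $z\in\Gamma$, let $\xi_z$ be the body whose cell contains $(g(z),0)$, if there is exactly one. Let $b(z,\gamma)$ be the element of $S_\gamma$ within $\omega$ of $y_1(\xi_{z+\gamma})-y_1(\xi_z)$ modulo $1$, if it exists. This field is stationary.

By Lemma~\ref{lem:good}, Proposition~\ref{prop:base}(4), and \eqref{eq:pg}, the following holds with probability at least $1-C\gap$. Every point of $B_{R_3}(0)$ is good, the bodies $\xi_z$ with $|z|\le2R_2$ are defined, and in this range $u_{\xi_{z+\be_k}}-u_{\xi_z}$ is within $1/10$ of $g_k$.

On this event the ideal counterpart of $\xi_z$ lies in column $\lambda+g(z)$, for a fixed $\lambda$. By Lemma~\ref{lem:ideal}(3), the site $0$ is then sound, and it is locked if and only if $\xi_0$ is. Lemma~\ref{lem:robust} shows that the origin lies in the cell of a locked body with probability at least $2\gs(\varphi)/m-C\gap$. Each such cell has volume at most $1+2\varepsilon$.
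\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:univ}]
Combining \eqref{eq:volume} with Lemma~\ref{lem:count} gives
\[
\rho\le1-\kappa\gs(\varphi)-(\tfrac12-C\varepsilon)\gap.
\]
The constant $C$ does not depend on $\varepsilon$ or on the packing, so for small $\varepsilon$ we have $\rho(K)\le1-\kappa\gs(\varphi)$. Proposition~\ref{prop:lower} gives the reverse inequality.
\end{proof}

\section{Local inequalities and the Lasserre hierarchy}\label{sec:las}

\subsection{A model frustrated at every scale}

We now describe a model on $\Z^2$ that offers a reward for solving a parity problem on a finite region of any size. The problem never has a solution, but on a large region this cannot be seen locally.

Each site records whether it belongs to a set $Z$, together with signs $x_e=\pm1$ for the edges leading right and up from it. A site $z\in Z$ is a \emph{corner} if neither its left neighbor nor its lower neighbor is in $Z$. It is a \emph{notch} if both are in $Z$ but $z-(1,1)$ is not. We ask that the product of $x_e$, over the edges joining $z$ to other sites of $Z$, be $-1$ at a corner and $+1$ at any other site of $Z$. If this fails, $z$ is \emph{violated}. The energy at a site is
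\[
\varphi=1+1_{\text{violated}}+2\cdot1_{\text{notch}}-1_{\text{corner}}.
\]

\begin{lemma}\label{lem:gs}
This model has $\gs(\varphi)=1$.
\end{lemma}

\begin{proof}
The empty set has energy $1$ at every site. For the lower bound, truncating to a large box shows that it suffices to prove that $\varphi-1$ has nonnegative sum over each finite connected component of $Z$.

Form a planar complex from the sites, edges, and unit squares of the component. Assign each edge and square to its upper right vertex. The Euler characteristic is then the number of corners minus the number of notches, and it is at most $1$. If there is a notch, there are thus at most twice as many corners as notches. If there is none, there is exactly one corner. Some site is then violated, because each edge occurs twice in the product of all the conditions.
\end{proof}

Let $L\ge5$, and let $Z_L$ be the periodic union of $L\times L$ squares separated by single empty rows and columns. Fix the signs outside the squares, and regard the signs inside as variables. The degree of a function of finitely many signs is that of its multilinear expansion. The following is the construction of \cite{Gri,Sch}, applied to a grid.

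\begin{lemma}\label{lem:pseudo}
There is a linear functional $\pE$ on functions of degree less than $L$, with the same periods as $Z_L$, such that $\pE1=1$ and $\pE g^2\ge0$ whenever $g$ has degree less than $L/2$. The mean of $\pE\varphi$ over all sites is $1-(L+1)^{-2}$.
\end{lemma}

\begin{proof}
First consider one square, with corner $z_0$. For a set $B$ of its sites, let $\partial B$ be the set of edges of the square joining $B$ to its complement. Suppose $|\partial B|<L$. Then some row and some column contain no edge of $\partial B$, and after taking complements we may assume that they are disjoint from $B$. Every row and column meeting $B$ then contains an edge of $\partial B$. So $|B|\le(|\partial B|/2)^2<L^2/4$.

For a set $A$ of fewer than $L$ edges, let $x^A=\prod_{e\in A}x_e$. If $A=\partial B$ with $|B|<L^2/4$, define $\pE x^A$ to be $-1$ when $z_0\in B$ and $+1$ otherwise. If $A$ is not a boundary, define $\pE x^A=0$.

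Call two sets of fewer than $L/2$ edges equivalent if their symmetric difference is a boundary. The matrix $(\pE x^Ax^{A'})$ is block diagonal with respect to this relation. For three sets in one class, the three corresponding sets $B$ have a symmetric difference with empty boundary and fewer than $L^2$ elements, so it is empty. Hence each block has the form $ss^T$ for a vector $s$ of signs, and the matrix is positive semidefinite. Taking $B$ to be a single site shows that $\pE1_{\text{violated}}=0$.

For monomials involving several squares, take the product of these values. The resulting matrices are principal submatrices of tensor products, so they are positive semidefinite. Finally, $Z_L$ has no notches and has one corner for every $(L+1)^2$ sites.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $K$ be the polytope attached to this model, so that $\rho(K)=1-\kappa$. Each choice $x$ of signs on $Z_L$ gives a configuration, and hence a saturated packing $X_x$ by Proposition~\ref{prop:lower}. All these packings lie in one periodic discrete set $\mathcal P$, because $\varepsilon$ is rational. For $q\in\mathcal P$, the indicator $1_q$ of the event $q\in X_x$ depends only on the pattern below $q$, and so on at most $C$ signs, where $C$ does not depend on $L$. By Proposition~\ref{prop:lower} and Lemma~\ref{lem:pseudo}, the sum of $\pE1_q$ per unit volume is
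\[
\rho_L=1-\kappa\big(1-(L+1)^{-2}\big)=\rho(K)+\frac{\kappa}{(L+1)^2}.
\]

For (1), take $L=4Ct+5$. For $S\subseteq\mathcal P$ with $|S|\le2t$, put
\[
\nu(\{S\})=\pE\prod_{q\in S}1_q.
\]
The product is its own square and has degree less than $L/2$, so $\nu(\{S\})\ge0$. It vanishes identically unless $S$ is a packing, and $\nu(\{\emptyset\})=1$. The integral in Definition~\ref{def:las} equals
\[
\pE\Big(\sum_{|S|\le t}g(S)\prod_{q\in S}1_q\Big)^2\ge0.
\]
The measure $\nu$ is invariant under a lattice of full rank. Averaging its translates over a fundamental domain gives a correlation measure of order $2t$, and so $\las_t(K)\ge\rho_L$.

For (2), let $f$ be a local inequality with radius $R$ and constant $v$. Interpret $f(X_x,q,u)$ as $0$ when $q\notin X_x$. The quantities
\[
1-\sum_{q\in\mathcal P}f(X_x,q,u)\qquad\text{and}\qquad\int f(X_x,q,u)\,du-v1_q
\]
are nonnegative, and each depends on at most $CR^2$ signs. Each is the square of a function of the same signs, so $\pE$ is nonnegative on them once $L>2CR^2$. Average the first over $u$ and sum the second over $q$, in a fundamental domain. Adding the results gives $v\rho_L\le1$, and we can take $L=O(R^2)$.
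\end{proof}

\subsection{Transcendental densities}

We use the main theorem of Watson and Cubitt \cite{WC}. They construct a translation-invariant, nearest-neighbor classical Hamiltonian on $\Z^2$, with integer penalties for mismatched tiles and for rejecting computations, that has the following property. Every language in $\mathsf{NEEXP}$ (nondeterministic doubly exponential time) can be decided in exponential time, given an oracle that approximates its ground state energy per site to any requested number of bits.

\begin{proof}[Proof of Theorem~\ref{thm:trans}]
This Hamiltonian is a lattice model $\varphi$. If $\gs(\varphi)$ were algebraic, its first $k$ bits could be computed in time polynomial in $k$. That would give $\mathsf{NEEXP}\subseteq\mathsf{EXP}$, contrary to the time hierarchy theorem. So $\gs(\varphi)$ is transcendental. The polytope from Theorem~\ref{thm:univ} has density $\vol(K)(1-\kappa\gs(\varphi))$, where $\vol(K)$ and $\kappa$ are positive rational numbers.
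\end{proof}

\subsection{When the hierarchy is sharp}

We end with the positive result mentioned in the introduction.

\begin{proposition}\label{prop:finite}
If $K$ has a local inequality with constant $v$, then $\las_t(K)\le1/v$ for all sufficiently large $t$.
\end{proposition}

\begin{proof}
We first saturate packings by a local rule. Take a grid of closed cubes so small that each cube holds at most one body. Color the cubes periodically, so that points in different cubes of the same color never conflict, and translate the colored grid at random. Treat the colors in turn. In each cube, add the lexicographically first point that keeps the set a packing, if there is one. The result $X^+$ is saturated, and its intersection with any ball is determined by the grid and by $X$ in a ball whose radius is larger by a constant.

Let $B$ be a sufficiently large closed ball about the origin, and let $t$ be at least the size of every packing in $B$. Let $\nu$ be a correlation measure of order $2t$. By the proof of \cite[Theorem~2]{dLV}, there is a random packing $X$ in $B$, unique in law, whose expected number of subsets in any Borel family is the $\nu$-measure of that family. By uniqueness, the law of $X$ in a smaller ball is invariant under translations that keep this ball inside $B$. Therefore
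\[
1\ge\E\sum_{x\in X^+}f(X^+,x,0)=\E\sum_{x\in X^+\cap[0,1)^n}\int f(X^+,x,u)\,du\ge v\,\E\,|X\cap[0,1)^n|.
\]
The last expectation is the quantity maximized in Definition~\ref{def:las}.
\end{proof}

The proof of the Kepler conjecture \cite{Hales,HF} supplies a local inequality for the unit ball in $\R^3$ with the optimal constant $v=4\sqrt2$. In Lagarias's formulation \cite{Lag}, a local rule cuts space into regions, each region distributes its volume with signs among the nearby centers, and every center of a saturated packing receives at least $4\sqrt2$. Spreading each share uniformly over its region and then mollifying in $u$ gives a function as in Definition~\ref{def:local}. Proposition~\ref{prop:finite} thus shows that $\las'_t(\R^3)$ equals the optimal number of spheres per unit volume for some finite $t$. By \cite{Li}, this $t$ must exceed $1$.

\begin{remark}
We have not tried to estimate the dimension in Theorem~\ref{thm:main}, and we do not know whether the conclusion can hold in $\R^3$. Nor do we know whether it holds for a smooth body, or for the Euclidean ball in some dimension.
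\end{remark}

\begin{thebibliography}{99}

\bibitem{AI} D.\ Aharonov and S.\ Irani, \emph{Hamiltonian complexity in the thermodynamic limit}, Proc.\ 54th ACM Symposium on Theory of Computing, 2022. arXiv:2107.06201

\bibitem{CE} H.\ Cohn and N.\ Elkies, \emph{New upper bounds on sphere packings I}, Ann.\ of Math.\ (2) \textbf{157} (2003), 689--714.

\bibitem{CKMRV} H.\ Cohn, A.\ Kumar, S.~D.\ Miller, D.\ Radchenko, and M.\ Viazovska, \emph{The sphere packing problem in dimension 24}, Ann.\ of Math.\ (2) \textbf{185} (2017), 1017--1033.

\bibitem{CS} H.\ Cohn and A.\ Salmon, \emph{Sphere packing bounds via rescaling}, preprint, 2021. arXiv:2108.10936

\bibitem{ConS} J.~H.\ Conway and N.~J.~A.\ Sloane, \emph{What are all the best sphere packings in low dimensions?}, Discrete Comput.\ Geom.\ \textbf{13} (1995), 383--403.

\bibitem{FT} L.\ Fejes T\'oth, \emph{Some packing and covering theorems}, Acta Sci.\ Math.\ (Szeged) \textbf{12} (1950), 62--67.

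\bibitem{GT} R.\ Greenfeld and T.\ Tao, \emph{Undecidability of translational monotilings}, 2023. arXiv:2309.09504

\bibitem{Gri} D.\ Grigoriev, \emph{Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity}, Theoret.\ Comput.\ Sci.\ \textbf{259} (2001), 613--622.

\bibitem{Hales} T.~C.\ Hales, \emph{A proof of the Kepler conjecture}, Ann.\ of Math.\ (2) \textbf{162} (2005), 1065--1185.

\bibitem{HF} T.~C.\ Hales and S.~P.\ Ferguson, \emph{A formulation of the Kepler conjecture}, Discrete Comput.\ Geom.\ \textbf{36} (2006), 21--69.

\bibitem{dLV} D.\ de Laat and F.\ Vallentin, \emph{A semidefinite programming hierarchy for packing problems in discrete geometry}, Math.\ Program.\ \textbf{151} (2015), 529--553.

\bibitem{Lag} J.~C.\ Lagarias, \emph{Bounds for local density of sphere packings and the Kepler conjecture}, Discrete Comput.\ Geom.\ \textbf{27} (2002), 165--193.

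\bibitem{LS} J.~C.\ Lagarias and P.~W.\ Shor, \emph{Keller's cube-tiling conjecture is false in high dimensions}, Bull.\ Amer.\ Math.\ Soc.\ (N.S.) \textbf{27} (1992), 279--283.

\bibitem{Li} R.\ Li, \emph{Dual linear programming bounds for sphere packing via discrete reductions}, 2022. arXiv:2206.09876

\bibitem{McM} P.\ McMullen, \emph{Convex bodies which tile space by translation}, Mathematika \textbf{27} (1980), 113--121.

\bibitem{Mie} J.\ Mi\c{e}kisz, \emph{Stable quasicrystalline ground states}, J.\ Stat.\ Phys.\ \textbf{88} (1997), 691--711.

\bibitem{OpenAI} OpenAI, \emph{A sharp Fourier certificate for planar circle packing}, preprint, 2026. \texttt{github.com/openai/math}

\bibitem{Radin} C.\ Radin, \emph{Tiling, periodicity, and crystals}, J.\ Math.\ Phys.\ \textbf{26} (1985), 1342--1344.

\bibitem{Rogers} C.~A.\ Rogers, \emph{The closest packing of convex two-dimensional domains}, Acta Math.\ \textbf{86} (1951), 309--321.

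\bibitem{Salmon} A.\ Salmon, \emph{Linear programming bounds for fibered sphere packings}, preprint, 2026. arXiv:2607.25254

\bibitem{Sch} G.\ Schoenebeck, \emph{Linear level Lasserre lower bounds for certain $k$-CSPs}, Proc.\ 49th IEEE Symposium on Foundations of Computer Science, 2008, pp.~593--602.

\bibitem{Via} M.~S.\ Viazovska, \emph{The sphere packing problem in dimension 8}, Ann.\ of Math.\ (2) \textbf{185} (2017), 991--1015.

\bibitem{Vor} G.\ Voronoi, \emph{Nouvelles applications des param\`etres continus \`a la th\'eorie des formes quadratiques. Deuxi\`eme m\'emoire}, J.\ Reine Angew.\ Math.\ \textbf{134} (1908), 198--287.

\bibitem{WN} Z.\ Wang and M.\ Navascu\'es, \emph{Two-dimensional translation-invariant probability distributions: approximations, characterizations and no-go theorems}, Proc.\ R.\ Soc.\ A \textbf{474} (2018), 20170822.

\bibitem{WC} J.~D.\ Watson and T.~S.\ Cubitt, \emph{Computational complexity of the ground state energy density problem}, Proc.\ 54th ACM Symposium on Theory of Computing, 2022. arXiv:2107.05060

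\end{thebibliography}
\end{document}
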